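\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Drag}{Drag}
\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\oK{\overline{K}}

\title{The rational homology of $\Aut(F_n)$ in dimensions at most $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that $\HH_k(\Aut(F_n);\Q)$ and $\HH_k(\Out(F_n);\Q)$ vanish for $0<k\leq n$, with the single exception $k=n=4$. In particular, these groups satisfy rational homological stability with slope one. This improves the range $n\geq 5(k+1)/4$ obtained by Hatcher and Vogtmann in 1998. We also prove a slope one vanishing theorem with coefficients in tensor powers of the abelianization. The proof rests on relations that come from dragging the end of an edge around a graph.
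\end{abstract}

\section{Introduction}

Let $F_n$ be the free group of rank $n$. The group $\HH_k(\Aut(F_n))$ is independent of $n$ once $n$ is large \cite{Hatcher,HVCerf}, and Galatius \cite{Galatius} showed that its stable value is finite for $k>0$. Thus all the reduced rational homology of $\Aut(F_n)$ is unstable. See \cite{CHKV} for an account of the known classes.

It is a long-standing problem to find out how large $n$ must be for the rational homology to vanish; see the problem list of Bridson and Vogtmann \cite{BV}. To our knowledge, the best bound has been that of Hatcher and Vogtmann \cite{HVRational}, namely $n\geq 5(k+1)/4$. On the other hand, no nonzero class with $0<k<n$ has been found. The only known one with $k=n$ is the first Morita class, which spans $\HH_4(\Aut(F_4);\Q)\cong\HH_4(\Out(F_4);\Q)\cong\Q$ \cite{HVRational,Morita,CHKV}.

\paragraph{Main theorems.}
We show that there are no others.

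\begin{theorem}\label{theorem:main}
If $0<k\leq n$ and $(k,n)\neq(4,4)$, then
$$\HH_k(\Aut(F_n);\Q)=\HH_k(\Out(F_n);\Q)=0.$$
\end{theorem}

\noindent
The condition $k\leq n$ cannot be relaxed to $k\leq n+1$, since $\HH_8(\Out(F_7);\Q)\neq0$ by a calculation of Bartholdi \cite{Bartholdi}. Hence the stable range for $\HH_8$ begins exactly at $n=8$. We do not determine the exact stable range for every $k$.

Our second theorem concerns the coefficient system $H=\HH_1(F_n;\Q)$.

\begin{theorem}\label{theorem:twisted}
If $s\geq1$ and $p<n-s/2$, then $\HH_p(\Aut(F_n);H^{\otimes s})=0$.
\end{theorem}

\noindent
The inequality cannot be made weak for any $n\geq1$, because $\det^2$ is a summand of $H^{\otimes 2n}$.

\paragraph{The method.}
Our strategy resembles that of Putman's presentation of the Torelli group \cite{Putman}. There the quotient of a natural complex falls one degree short of the required connectivity. Putman gains that degree in the quotient alone, by means of a few kinds of extra cells, and he finds his relations by dragging subsurfaces and ends of handles around loops.

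Our situation is parallel. Every basepointed graph is a wedge of indecomposable ones. The Degree Theorem of \cite{HVCerf} implies that the chain complex of indecomposable marked graphs of rank $n$ is exact below dimension $n-1$. We prove that after dividing by $\Aut(F_n)$ it becomes exact in dimension $n-1$ for $n\geq2$, and in dimension $n$ for $n\neq4,5$. The chains responsible for this are obtained by dragging a marked point around a loop that misses the basepoint. We never need to list the orbits of graphs.

\paragraph{History and comments.}
The cases $k\leq7$ of Theorem \ref{theorem:main} were known from computer calculations \cite{HVRational,Gerlits}. The groups in Theorem \ref{theorem:twisted} vanish for large $n$ by a theorem of Djament and Vespa \cite{DV}, and Randal-Williams \cite{RW} gave a range of slope $1/2$.

Wedge decompositions of graphs of bounded degree are already used in \cite{HVCerf,HVRational}. Deducing stability from a vanishing line for indecomposables is the method of Galatius, Kupers, and Randal-Williams \cite{GKRW}, of which we need only an elementary rational form. Hepworth \cite{Hepworth} proved the corresponding connectivity statement for free decompositions of $F_n$. Kupers, Miller, and Patzt \cite{KMP} obtained slope one for $\GL_n(\Z)$, with $2$ inverted, by improving such a vanishing line by one. Our gluing operations are the assembly maps of Conant, Hatcher, Kassabov, and Vogtmann \cite{CHKV}. The translation of trees into Lie words goes back to Kontsevich \cite{Kontsevich,CV}.

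\paragraph{Outline.}
We set up the chain complexes in \S\ref{section:prelim} and derive some relations in small rank in \S\ref{section:relations}. The main theorems are proved in \S\ref{section:main}, assuming two propositions whose proofs occupy \S\ref{section:trees} and \S\ref{section:necklaces}.

\paragraph{Conventions and notation.}
All chains have rational coefficients. We use the word \emph{dimension} for the homological grading and reserve \emph{degree} for the invariant of graphs defined in \S\ref{section:degree}.

\section{Preliminaries}\label{section:prelim}

\subsection{Complexes of graphs}

A \emph{graph} will be a finite connected graph $G$ with a base vertex $\ast$ and with $s\geq0$ labeled \emph{legs} attached to its vertices. Legs are not edges, but they count toward valence. Every vertex other than $\ast$ must have valence at least $3$. A \emph{forest} is a set $F$ of edges containing no cycle, and we orient it by ordering its edges.

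Let $K(n,s)$ be spanned by the isomorphism classes of pairs $(G,F)$ with $G$ of rank $n$, where reversing the orientation changes the sign. The dimension of $(G,F)$ is $|F|$, and
$$d(G,e_1\wedge\dots\wedge e_k)=\sum_i(-1)^{i-1}\bigl((G/e_i,F\setminus e_i)-(G,F\setminus e_i)\bigr).$$
This is the usual cubical complex computing the rational homology of $F_n^s\rtimes\Aut(F_n)$, the group called $\Gamma_{n,s+1}$ in \cite{CHKV}. We will use the following chain maps.
\begin{itemize}
\item The product $x\cdot y$, which identifies base vertices. Multiplication by the single loop $\sigma\in K(1,0)$ is injective and induces the stabilization map.
\item The \emph{gluing} $g_{ij}$, which joins legs $i$ and $j$ into an edge outside the forest.
\item The \emph{closing} $c_i$, which turns leg $i$ into an edge outside the forest ending at $\ast$.
\item The \emph{doubling} $\Delta_i$, which adds a new leg at the vertex carrying leg $i$.
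\item The map $\pi_i$, which moves leg $i$ to $\ast$ and suppresses the vertex it leaves if that vertex becomes bivalent. Cubes that degenerate are sent to zero.
\end{itemize}

Let $\oK(n,s)$ be the quotient of $K(n,s)$ by the graphs with a leg at $\ast$. The $\pi_i$ are commuting idempotents, so we can also regard $\oK(n,s)$ as the image of $\prod(1-\pi_i)$. We do this whenever we glue legs of a class in $\oK(n,s)$. Finally, set
$$L(n,s)=\oK(n,s)/\sigma\oK(n-1,s),$$
and let $\partial:\HH_k(L(n,s))\to\HH_{k-1}(\oK(n-1,s))$ be the connecting map.

\subsection{Dragging and the Degree Theorem}\label{section:degree}

The \emph{degree} of $G$ is $\sum_{v\neq\ast}(|v|-2)$, where $|v|$ is the valence. This filters our complexes. The dimension of $(G,F)$ is at most the degree of $G$. Equality holds exactly when $G$ is trivalent away from $\ast$ and $F$ is a spanning tree.

Let $\gamma=\sum\gamma_e e$ be a $1$-cycle of $G$. Let $G_e$ be $G$ with a new leg at the midpoint of the oriented edge $e$, and call the two halves $e'$ and $e''$. Define
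$$\Drag((G,F)\otimes\gamma)=\sum_e\gamma_e\,(G_e,(e'-e'')\wedge F).$$
If $e\in F$, then we replace $e$ in $F$ by either half; the result is the same.

\begin{lemma}\label{lemma:degree}
Dragging induces isomorphisms $\HH_{k-s}(\Aut(F_n);H^{\otimes s})\cong\HH_k(\oK(n,s))$, under which permutations of legs act as signed permutations of tensor factors. Moreover, the degree $k$ graded piece of $\oK(n,s)$ has homology only in dimension $k$.
\end{lemma}

\begin{proof}
Call an edge a \emph{stem} if it cuts off a tree not containing $\ast$. The graphs without stems span a subcomplex. The quotient by it is acyclic in each degree: filter by the number of edges, and observe that the simplicial complex of forests of a graph with a separating edge is a cone.

On graphs without stems, forget the last leg and filter by the dimension of the resulting pair $(G,F)$. The pairs lying over $(G,F)$ form the cellular chain complex of $(G,\ast)$, with the edges outside $F$ subdivided. Its homology is $\HH_1(G)$, in dimension $1$, and $\Drag$ is the inclusion of this homology. Iterating, we get a filtered quasi-isomorphism from the complex $K(n,0)$ with coefficients in $H^{\otimes s}$ to $\oK(n,s)$. It raises both dimension and degree by $s$.

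The Degree Theorem \cite{HVCerf} says that the marked graphs of degree at most $k$ span a $(k-1)$-connected subcomplex of the spine of Auter space. (By the cone argument, it is immaterial whether separating edges are allowed.) So before we divide by $\Aut(F_n)$, the degree $k$ graded piece is exact below its top dimension $k$. It consists of projective $\Q[\Aut(F_n)]$-modules, since stabilizers are finite. It therefore stays exact in those dimensions after tensoring with any module.
\end{proof}

\subsection{Indecomposable graphs}

For $(n,s)\neq(0,0)$, let $I(n,s)$ be the quotient of $\oK(n,s)$ by all products of two nontrivial graphs. The complexes $I(0,s)$ are acyclic, and the homology of $I(1,0)$ is $\Q\sigma$. Filtering by the number of factors gives the following.

\begin{lemma}\label{lemma:factors}
The complex $L(n,s)$ has a finite filtration whose associated graded homology is spanned freely by graded commutative products of classes from the groups $\HH_\ast(I(n_i,s_i))$ with $(n_i,s_i)\neq(1,0)$. Here $\sum n_i=n$, and the legs are distributed among the factors. \qed
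\end{lemma}

Consider an indecomposable graph $G\neq\sigma$. The edges at $\ast$ are its \emph{spokes}. Deleting $\ast$ and the spokes leaves the connected \emph{inner graph}, whose rank $r$ is the \emph{inner rank} of $G$. We give $\sigma$ inner rank $0$. There are $n-r+1$ spokes, and the degree of $G$ is $n+s-1+r$.

\begin{definition}
The \emph{level} of a $k$-dimensional chain of rank $n$ with $s$ legs is $k-(n+s-1)$. We write $\HH_{(\lambda)}$ for homology at level $\lambda$. For a complex $X$ of indecomposable graphs, $X^{\leq r}$ is the part of inner rank at most $r$, and $\gr_rX=X^{\leq r}/X^{\leq r-1}$.
\end{definition}

The complex $\gr_rI(n,s)$ is a direct summand of a graded piece of $\oK(n,s)$. By Lemma \ref{lemma:degree}, its homology is the space $Z_r(n,s)$ of its cycles of level $r$. Hence $\HH_{(\ast)}(I(n,s))$ is the homology of
\begin{equation}\label{eq:Z}
\cdots\longrightarrow Z_2(n,s)\longrightarrow Z_1(n,s)\longrightarrow Z_0(n,s)\longrightarrow0.
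\end{equation}
In particular, it vanishes at negative levels. Elements of $Z_r(n,s)$ involve only trivalent graphs with spanning trees. By the cone argument, these graphs have no stems.

Set $B(n)=\HH_{(0)}(I(n,2))$. Gluing the second leg of one graph to the first leg of another defines an associative \emph{composition} $B(n)\otimes B(n')\to B(n+n'+1)$, which we write as juxtaposition. Exchanging the two legs is a graded anti-automorphism of the algebra $B=\bigoplus B(n)$. We call it \emph{reversal}.

\section{Relations in small rank}\label{section:relations}

Let $\alpha$ generate $\HH_2(\oK(1,2))=\HH_0(\Aut(F_1);H^{\otimes2})=\Q$. Exchanging the legs negates $\alpha$.

\begin{lemma}\label{lemma:rankthree}
The following maps are zero:
$$g_{56}:\HH_6(\oK(3,6))\to\HH_6(\oK(4,4)),\qquad c_5:\HH_6(\oK(3,5))\to\HH_6(\oK(4,4)).$$
\end{lemma}

\begin{proof}
Consider $x\in\HH_6(\oK(3,5))$ and $i\leq4$. Give the new leg of $\Delta_ix$ the label $6$. Then $\Delta_ix$ is the sum of three terms: $x$ with leg $6$ added at $\ast$, a class with leg $i$ at $\ast$, and a class $J_ix\in\HH_6(\oK(3,6))$.

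Let $Y_ix$ be obtained by joining legs $i$ and $5$ of $x$ to a new trivalent vertex that carries a leg labeled $i$. Collapsing one of the two new edges shows that $Y_ix=g_{56}\Delta_ix$ in homology. So in $\HH_6(\oK(4,4))$ we have
\begin{equation}\label{eq:tripod}
Y_ix=c_5x+g_{56}J_ix.
\end{equation}
The left side is unchanged if we first apply the transposition $(i\,5)$ to $x$.

Write $F_3=\langle u,p,q\rangle$, and let $M$ be the automorphism that sends $u$ to $u[p,q]$ and fixes $p$ and $q$. Take
$$x=[M]\otimes u\otimes u\otimes p\otimes q\otimes u\in\HH_1(\Aut(F_3);H^{\otimes5}).$$
Both $(1\,5)$ and $(1\,2)$ negate $x$. Thus $Y_1x=0$, and \eqref{eq:tripod} shows that $(1\,2)$ negates $g_{56}J_1x$. In other words, $g_{56}$ kills the antisymmetrization of the tensor $J_1x\in\HH_0(\Aut(F_3);H^{\otimes6})$ in the slots $1,2$.

The doubling map is induced by the diagonal of $F_3$. On the mapping torus of $M$, the reduced diagonal is given by the Johnson homomorphism (cf.\ \cite{Johnson}), which takes $u$ to $\pm(p\otimes q-q\otimes p)$. So up to sign $J_1x$ has $p\otimes q-q\otimes p$ in the slots $1,6$ and has $u,p,q,u$ in the slots $2,3,4,5$. The invariant functional
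$$\det(v_1,v_2,v_4)\det(v_3,v_5,v_6)$$
is nonzero on this tensor, and it is alternating in the slots $1,2$ and in the slots $5,6$.

By Zariski density and Schur--Weyl duality, $\HH_0(\GL_3(\Z);H^{\otimes6})$ is the Specht module of shape $(2,2,2)$. The map $g_{56}$ factors through the part that is alternating in the slots $5,6$. This part is the irreducible $S_4$-module of shape $(2,1,1)$, and we have found a nonzero element of it that $g_{56}$ kills. Hence $g_{56}=0$.

Now \eqref{eq:tripod} shows that $c_5x$ is unchanged by applying any $(i\,5)$ to $x$, for every $x$. So $c_5$ factors through $\HH_1(\Aut(F_3);\bigwedge^5H)=0$.
\end{proof}

In the next lemma, the first factor of each product has legs $1,2$ and the second has legs $3,4$.

\begin{lemma}\label{lemma:beta}
There are classes $\beta\in\HH_3(L(2,2))$ and $\beta'\in\HH_4(L(3,2))$ with
$$\partial\beta=\alpha,\qquad\alpha\cdot\beta=\beta\cdot\alpha,\qquad\beta\cdot\beta=\beta'\cdot\alpha.$$
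\end{lemma}

\begin{proof}
Given $(G,F)$, replace leg $1$ by an edge $f$ ending at $\ast$, put leg $1$ at the midpoint of $f$, and take the forest $(f'-f'')\wedge F$. Call this operation $z_0$. It vanishes by symmetry if leg $1$ was at $\ast$. Write $\Delta=\Delta_1$, and let $c$ close the leg created by $\Delta$. Modulo graphs with a leg at $\ast$, we have $dz_0+z_0d=c\Delta$. All three operations descend to the complexes $L(n,s)$.

If $x$ is a cycle of $L(n,s)$ and $\Delta x=dy$, then $z(x)=z_0x-cy$ is a cycle of $L(n+1,s)$. Modulo the image of $c$ on homology, its class depends only on that of $x$. We may take $z(x\cdot x')=z(x)\cdot x'$ when leg $1$ belongs to $x$.

Since $\HH_2(\oK(1,3))=0$, we can set $\beta=z(\alpha)$. The decomposition of $\Delta\alpha$ into three terms, as in the previous proof, shows that a lift of $\beta$ to $\oK(2,2)$ has boundary $\sigma\alpha$. Thus $\partial\beta=\alpha$. The central element $-1\in\GL_2(\Z)$ shows that $\HH_s(\oK(2,s))=0$ for odd $s$. In particular $\HH_3(L(2,3))=0$, so we can set $\beta'=z(\beta)$.

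The class $\alpha\cdot\beta-\beta\cdot\alpha$ is killed by $\partial$, so it comes from $\HH_1(\Aut(F_3);H^{\otimes4})$. This group is zero by the Hochschild--Serre sequence. Indeed, $\HH_1(\GL_3(\Z);H^{\otimes4})=0$ by \cite{BMS}, and $-1$ acts by $-1$ on $\HH_1(\mathrm{IA}_3)\otimes H^{\otimes4}=H^\ast\otimes\bigwedge^2H\otimes H^{\otimes4}$. This proves the second identity.

Applying $z$ to it gives the third identity modulo $c(\HH_6(L(3,5)))$. Since $\HH_5(\oK(2,5))=0$, every class in $\HH_6(L(3,5))$ lifts to $\oK(3,5)$. It is therefore killed by $c$, by Lemma \ref{lemma:rankthree}.
\end{proof}

\section{The main theorems}\label{section:main}

We need two propositions about indecomposable graphs. They are proved in \S\ref{section:trees} and \S\ref{section:necklaces}.

\begin{proposition}\label{proposition:trees}
\mbox{}
\begin{enumerate}
\item We have $\HH_{(0)}(I(n,1))=0$ for all $n$, and $\HH_{(0)}(I(n,0))=0$ for $n\geq2$.
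\item The algebra $B$ is generated by $B(1)$ and $B(2)$, each of which is at most $1$-dimensional.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{proposition:necklaces}
For $n\geq2$, the space $\HH_{(1)}(I(n,0))$ is a subquotient of the space of elements of $B(n-1)$ fixed by reversal.
\end{proposition}

\begin{proof}[Proof of Theorems \ref{theorem:main} and \ref{theorem:twisted}]
There are three steps.

\setcounter{step}{0}
\begin{step}
We have $\HH_k(L(n,s))=0$ for $k<n+s/2$.
\end{step}

Consider a factor in Lemma \ref{lemma:factors}. By \eqref{eq:Z} and Proposition \ref{proposition:trees}, its dimension is at least $n_i$ if $s_i=0$, at least $n_i+1$ if $s_i=1$, and at least $n_i+s_i-1$ in general. In every case it is at least $n_i+s_i/2$, which proves the claim.

It follows that for $k<n+s/2$ the group $\HH_k(\oK(n,s))$ injects into its stable value. That value is zero for $s\geq1$ by \cite{DV}, and for $s=0$ and $k>0$ by \cite{Galatius}. This proves Theorem \ref{theorem:twisted} and shows that $\HH_k(\Aut(F_n))=0$ for $0<k<n$.

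\begin{step}
The group $\HH_n(I(n,0))$ is zero for $n\neq4,5$ and at most $1$-dimensional for $n=4,5$.
\end{step}

By the same estimates, products of two or more factors contribute nothing to $\HH_2(L(1,2))$ or $\HH_3(L(2,2))$. So these groups inject into $B(1)$ and $B(2)$, and the images of $\alpha$ and $\beta$ generate $B$. Reversal negates $\alpha$. It also negates $\beta$, because $\partial\beta=\alpha$.

Composition is a product followed by a gluing. Lemma \ref{lemma:rankthree} applied to $\alpha\cdot\alpha\cdot\alpha$ thus gives $\alpha^3=0$. Lemma \ref{lemma:beta} gives $\alpha\beta=\beta\alpha$ and $\beta^2\in B(3)\alpha=\Q\alpha^3=0$. Hence $B$ is spanned by
$$\alpha,\quad\beta,\quad\alpha^2,\quad\alpha\beta,\quad\alpha^2\beta,$$
which have ranks $1,2,3,4,6$. Reversal negates $\alpha$, $\beta$, and $\alpha^2\beta$. Now apply Proposition \ref{proposition:necklaces}.

\begin{step}
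We have $\HH_n(\Aut(F_n))=0$ for $n\geq1$ and $n\neq4$.
\end{step}

Set $\mu=g_{14}g_{23}(\alpha\cdot\alpha)\in\HH_4(\Aut(F_4))$. Its image in $\HH_4(\Out(F_4))$ is assembled from two copies of the generator of $\HH_2(\Gamma_{1,3})$. This is the first Morita class, which is nonzero \cite{CHKV}. Since $\HH_4(\Aut(F_3))=0$ \cite{HVRational}, the image of $\mu$ in $\HH_4(L(4,0))$ is nonzero. By Step 1 we have $\sigma\mu=0$, so $\mu=\partial\nu$ for some $\nu\in\HH_5(L(5,0))$. The class $\mu\cdot\mu$ is obtained by gluing legs of $\alpha\cdot\alpha\cdot\alpha\cdot\alpha$, so it vanishes in $\HH_8(\Aut(F_8))$ by Lemma \ref{lemma:rankthree}.

A product in Lemma \ref{lemma:factors} contributes to $\HH_n(L(n,0))$ only if each factor has dimension equal to its rank. By Step 2, the images of $\mu$ and $\nu$ span the possible factors. So $\bigoplus_{n\geq1}\HH_n(L(n,0))$ is spanned by monomials in $\mu$ and $\nu$. As $\nu$ is odd, it is spanned by $\mu$, $\nu$, and $\mu\cdot\nu$. Their images under $\partial$ are $0$, $\mu$, and $0$. Finally, the map
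$$\partial:\HH_{n+1}(L(n+1,0))\longrightarrow\HH_n(\Aut(F_n))$$
is onto because $\HH_n(\Aut(F_{n+1}))=0$. This proves the claim.

For $n\geq2$ the map $\HH_k(\Aut(F_n))\to\HH_k(\Out(F_n))$ is rationally surjective, by the transfer for a fibration whose fiber has Euler characteristic $1-n$. The statement about $\Out(F_n)$ follows.
\end{proof}

\section{Trees: the proof of Proposition \ref{proposition:trees}}\label{section:trees}

In \S\ref{section:cutting} we reduce to graphs that cannot be cut in two. In \S\ref{section:lie} we describe these by Lie words and find the relation imposed by dragging. We solve that relation in \S\ref{section:calculation}.

\subsection{Cutting graphs}\label{section:cutting}

\begin{definition}
A \emph{cut edge} of an indecomposable pair $(G,F)$ is an edge outside $F$ that separates the inner graph into two parts, each of which meets a spoke.
\end{definition}

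A cut edge remains one in every indecomposable term of $d(G,F)$. The only case to check is the collapse of a spoke at one of its ends, and this yields a decomposable graph or a leg at $\ast$. Let $J(n,s)$ be the quotient of $I(n,s)$ by the pairs that have a cut edge.

We compare $I$ and $J$ through a bar construction. Let $E(n,s)$ be spanned by pairs $(G,F)$ together with an oriented set of \emph{marked} cut edges. Each mark adds $1$ to the dimension, and the differential is $d$ plus the alternating sum of the ways of erasing a mark. Then $I\subset E$. The markings of a fixed pair form an acyclic complex unless it has no cut edge, so the projection $E^{\leq r}\to J^{\leq r}$ is a quasi-isomorphism for every $r$.

The marked edges cut the inner graph into a tree of \emph{pieces}. A piece is \emph{based} if it meets a spoke and \emph{bare} otherwise. Every leaf of the tree of pieces is based. A \emph{region} is a maximal connected union of bare pieces, so at least two marked edges leave each region. Let $E_g\subset E$ be the subcomplex in which the regions have total rank at most $g$. It contains $E^{\leq g}$.

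Filter $E_g/I$ by the number of marked edges that are not inside regions. Each graded piece is a sum of tensor products, taken modulo finite groups. There is a factor $I(n_v,s_v)$ for each based piece $v$, with marked half-edges counted as legs, and a factor for each region. Suppose that the based pieces carry classes of levels $\lambda_v\geq0$. Suppose also that the region $R$ has rank $g_R$, contains $a_R$ of the original legs, and carries a class of dimension $d_R\geq0$, counting its internal marks. If $b$ marked edges join two based pieces, then counting ranks and legs shows that the total level is
\begin{equation}\label{eq:level}
\sum_v\lambda_v+b+\sum_R(d_R+2-g_R-a_R).
\end{equation}
The same description applies to $\gr_r(E_g/I)$, with $\lambda_v$ equal to the inner rank of $v$.

\begin{lemma}\label{lemma:regions}
If $g_R=0$, then a nonzero class on $R$ has $d_R\geq a_R-1$. If $g_R=2$ and $a_R=0$, then it has $d_R\geq1$.
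\end{lemma}

\begin{proof}
Erasing marks as above, we can replace the complex of $R$ by the quotient complex of unmarked pairs in which every edge that separates two outgoing edges lies in the forest.

Suppose that $g_R=0$. Discard stems and forget a leg, as in Lemma \ref{lemma:degree}. The positions of that leg form the chain complex of a tree, including the outgoing edges, relative to the far ends of those edges. Its homology lies in dimension $1$. We can forget all legs but one in this way, which gives the first claim.

Suppose that $g_R=2$. Before we pass to the quotient, all $0$-dimensional pairs are homologous. One of them has two subgraphs of rank $1$ joined by an edge that separates the outgoing edges, and this pair is zero in the quotient.
\end{proof}

\begin{lemma}\label{lemma:lift}
The map $Z_0(n,s)\to\HH_{(0)}(J(n,s)^{\leq0})$ is onto.
\end{lemma}

\begin{proof}
By Lemma \ref{lemma:regions}, each region of rank $0$ contributes at least $1$ to \eqref{eq:level}. So $(E/I)^{\leq0}$ has no homology at level $0$.
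\end{proof}

\begin{lemma}\label{lemma:kernel}
Assume that $\HH_{(0)}(I(n',1))=0$ for $n'<n$. Let $x\in Z_0(n,s)$ map to zero in $J(n,s)$. If $s\leq1$, then $x$ is a boundary in $I(n,s)$. If $s=2$, then its class is a sum of compositions in $B$.
\end{lemma}

\begin{proof}
The cycle $x$ is the image under the connecting map of a level $1$ class of $(E/I)^{\leq0}$. So its class in $I$ comes from $\HH_{(1)}(E_0/I)$.

We estimate \eqref{eq:level}. Each region contributes at least $1$, and at least $2$ if it has none of the original legs. The tree of pieces has at least two leaves, and by hypothesis each leaf with none of the original legs contributes at least $1$. So the level is at least $2$ unless $s=2$ and there are exactly two pieces, each having one original leg and level $0$. The connecting map takes these remaining classes to compositions.
\end{proof}

\subsection{Lie words and the dragging relation}\label{section:lie}

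Pair two oriented pairs $(G,F)$ by the signed count of isomorphisms between them. This lets us treat chains as cochains. The adjoint $\delta$ of $d$ is the sum of the ways of splitting a vertex into a forest edge, minus the sum of the ways of adding an existing edge to the forest. In both cases the new forest edge is placed first.

Set $m=n+1$. A level $0$ generator of $J(n,s)^{\leq0}$ is a trivalent tree with $m$ spokes, whose forest consists of all inner edges and one spoke. Take that spoke as the root, label the other spokes by $x$, and label the legs by $h_1,\dots,h_s$. Ordering the forest amounts to ordering the vertices of this rooted tree. The coboundaries of trees with a $4$-valent vertex are the Jacobi relations. Modulo these, as in \cite{CV}, we obtain the part of the free Lie superalgebra on \emph{odd} generators $x,h_1,\dots,h_s$ that has $m-1$ letters $x$ and is linear in each $h_i$. We call its elements \emph{words}.

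The remaining coboundaries in $J(n,s)^{\leq0}$ are spanned by words of two kinds.
\begin{itemize}
\item \emph{Gradients}: take a tree with no spoke in the forest, and sum over the choices of a root spoke.
\item \emph{Cherries}: bracket monomials that contain some $[h_i,h_j]$. These arise from adding a stem to the forest.
\end{itemize}
Call a word \emph{null} if it lies in their span. By Lemma \ref{lemma:lift}, a word annihilates $Z_0(n,s)$ if and only if it is null. By the Jacobi relation, the sum of the ways of attaching a root to the middle of a spoke or leg of a tree is zero. Therefore
\begin{equation}\label{eq:gradient}
\text{if $v$ is a gradient, then $[x,v]$ is a sum of terms $[h_i,w_i]$.}
\end{equation}

Introduce another odd generator $h_0$. Let $D$ be the derivation with $Dx=h_0$ and $Dh_i=0$, and let $\tau$ exchange $h_0$ and $h_1$.

\begin{lemma}\label{lemma:drag}
Let $n\geq2$ and $s\geq1$. If a word $u$ annihilates $dZ_1(n,s)$, then $(1-\tau)Du$ is null.
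\end{lemma}

\begin{proof}
Take $c\in Z_0(n-1,s+1)$, with legs $h_0,\dots,h_s$. Glue $h_0$ to $h_1$ to form an edge $\epsilon$. Each inner graph now has a unique cycle $\gamma$, which we orient by $\epsilon$. Drag a new leg $h_1$ around $\gamma$, and call the result $\Theta c$. The differential of $\gr_1I$ preserves $\gamma$, so $\Theta c\in Z_1(n,s)$. It is enough to prove that
\begin{equation}\label{eq:pairing}
\langle\delta u,\Theta c\rangle=\pm\langle(1-\tau)Du,c\rangle,
\end{equation}
and for this we may assume that $u$ is a single tree.

For a spoke $j$ other than the root and an edge or leg $e$, form $P_j(e)$ by detaching $j$ from $\ast$ and attaching it to the midpoint of $e$. The edge leading from the new vertex toward the root lies in the forest, and the new vertex comes first in the ordering. If $e$ leads from a vertex toward the root and $e_1,e_2$ are the other branches at that vertex, then the Jacobi relation says that $P_j(e)=P_j(e_1)+P_j(e_2)$.

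The trivalent terms of $\delta u$ come from joining two spokes at a new vertex, which is connected to $\ast$ by a new forest edge $f$. Joining $j$ to the root gives $P_j(\mathrm{root})$. Let $N_{ij}$ be the result of joining two other spokes $i$ and $j$. If we remove $f$ from its forest, then the edges that can be added are $f$, $i$, and $j$. So $N_{ij}+P_j(i)+P_i(j)$ is a coboundary in $\gr_1I$. Modulo such coboundaries and Jacobi relations, we get
$$\delta u\equiv\sum_j\Bigl(P_j(\mathrm{root})-\sum_{i\neq j}P_j(i)\Bigr)\equiv\sum_j\Bigl(P_j(j)+\sum_{a=1}^sP_j(h_a)\Bigr).$$

Each term on the right has exactly one inner edge outside the forest. In a matching term of $\Theta c$, this edge must be $\epsilon$ or half of $\epsilon$. For $P_j(j)$, and for $P_j(h_a)$ with $a\geq2$, a match would force a graph of $c$ to have two legs at one vertex. This is impossible, since $c$ has no stems. The term $P_j(h_1)$ matches exactly those terms in which the dragged leg lies on $\epsilon$. The two halves of $\epsilon$ occur with opposite signs. They give the two ways of labeling the spoke $j$ and the leg $h_1$ of $u$ by $h_0$ and $h_1$. This proves \eqref{eq:pairing}.
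\end{proof}

\subsection{Solving the dragging relation}\label{section:calculation}

\begin{lemma}\label{lemma:solve}
Let $u$ be a word that annihilates $dZ_1(n,s)$. If $s=1$ and $n\geq2$, or if $s=2$ and $n\geq3$, then $u$ is null. For $s=n=2$, the null words have codimension at most $1$.
\end{lemma}

\begin{proof}
The ideal generated by the $h_i$ is free on the elements $\ad_x^a(h_i)$. Let $t_i$ be the odd derivation of this ideal that sends $\ad_x^a(h_i)$ to $\ad_x^{a+1}(h_i)$ and kills the other free generators. Distinct $t_i$ anticommute, and $\ad_x=\sum t_i$. We have
$$D(t_1^ah_1)=f_a(t_0,t_1)[h_0,h_1],\qquad f_a(t_0,t_1)=\sum_{i=0}^{a-1}(t_0+t_1)^i(-t_1)^{a-1-i}.$$
Let $\varepsilon_a\in\{0,1\}$ be the parity of $a$. Using $(t_0+t_1)^2=t_0^2+t_1^2$, we find that for $a\geq2$ and modulo $t_0^2$,
\begin{equation}\label{eq:f}
\begin{aligned}
f_a(t_0,t_1)&\equiv\varepsilon_at_1^{a-1}+(-1)^a\lfloor a/2\rfloor\,t_0t_1^{a-2},\\
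f_a(t_1,t_0)&\equiv t_1^{a-1}+\varepsilon_a\,t_0t_1^{a-2}.
\end{aligned}
\end{equation}
Put $U=[x,u]$, so that $DU=[h_0,u]+[x,Du]$. By Lemma \ref{lemma:drag} and \eqref{eq:gradient},
\begin{equation}\label{eq:condition}
\text{$(1-\tau)DU$ is a linear combination of cherries and terms $[h_i,w]$.}
\end{equation}

\medskip\noindent\emph{The case $s=1$.}
If $u\neq0$, then we can scale so that $U=t_1^mh_1$. Here cherries are fixed by $\tau$, and the terms $[h_i,w]$ involve only one of $t_0$ and $t_1$. Applying $1-\tau$ to \eqref{eq:condition}, we see that $f_m(t_0,t_1)-f_m(t_1,t_0)$ has no mixed monomials. But by \eqref{eq:f} its coefficient of $t_0t_1^{m-2}$ is $(-1)^m\lceil m/2\rceil$. Since $m\geq3$, this is a contradiction.

\medskip\noindent\emph{The case $s=2$.}
Write $U=\sum_{a+b=m}C_at_1^at_2^b[h_1,h_2]$. The elements linear in each of $h_0,h_1,h_2$ form a free module over the algebra generated by the $t_i$, with basis
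$$X=[[h_0,h_1],h_2],\qquad Y=[h_1,[h_0,h_2]].$$
We have $\tau X=X$ and $\tau Y=X-Y$. Define $\Phi(pX+qY)=p-p^\tau+q$, where $p^\tau$ is $p$ with $t_0$ and $t_1$ exchanged. Then $\Phi\tau=-\Phi$. Also, $\Phi$ takes cherries to combinations of the polynomials $t_1^j(t_0+t_2)^l$, and it takes each $[h_i,w]$ to a polynomial that omits $t_1$ or $t_2$. By \eqref{eq:condition}, the polynomial
$$\Phi(DU)=\sum_{a+b=m}C_a\Bigl((-1)^b\bigl(f_a(t_0,t_1)-f_a(t_1,t_0)\bigr)t_2^b-t_1^af_b(t_0,t_2)\Bigr)$$
is a combination of polynomials of these kinds.

Fix $1\leq j\leq m-3$ and put $l=m-1-j$. It follows that the coefficient of $t_1^jt_0t_2^{l-1}$ in $\Phi(DU)$ is $\varepsilon_l$ times the coefficient of $t_1^jt_2^l$. By \eqref{eq:f}, the first coefficient is
$$(-1)^{l-1}\bigl(\lceil(j+2)/2\rceil C_{j+2}-\lfloor(l+1)/2\rfloor C_j\bigr),$$
and for odd $l$ the second is $\varepsilon_jC_{j+1}$. Hence
\begin{equation}\label{eq:recurrence}
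\Bigl\lceil\frac{j+2}{2}\Bigr\rceil C_{j+2}-\Bigl\lfloor\frac{m-j}{2}\Bigr\rfloor C_j=\varepsilon_j\varepsilon_m\,C_{j+1}\qquad(1\leq j\leq m-3).
\end{equation}
Exchanging the roles of the two legs, we see that the numbers $(-1)^{a(m-a)}C_{m-a}$ satisfy the same equations. For odd $j$, the equation with index $m-j-2$ gives
\begin{equation}\label{eq:mirror}
\Bigl\lceil\frac{m-j}{2}\Bigr\rceil C_j=\frac{j+1}{2}\,C_{j+2}.
\end{equation}

Suppose that $m\geq4$. If $m$ is even and $j$ is odd, then these equations read
$$(j+3)C_{j+2}=(m-j-1)C_j,\qquad(j+1)C_{j+2}=(m-j+1)C_j.$$
So every $C_a$ with $a$ odd vanishes, and \eqref{eq:recurrence} determines $C_4,\dots,C_{m-2}$ from $C_2$. If $m$ is odd, then \eqref{eq:mirror} determines $C_3,C_5,\dots,C_{m-2}$ from $C_1$, and \eqref{eq:recurrence} then determines $C_2,C_4,\dots,C_{m-1}$. In both cases $(C_1,\dots,C_{m-1})$ lies in a fixed line.

The map $u\mapsto U=(t_1+t_2)u$ is injective, and $t_1^m[h_1,h_2]$ is not in its image. So the kernel of $u\mapsto(C_1,\dots,C_{m-1})$ is at most $1$-dimensional, and the words annihilating $dZ_1(n,2)$ form a space of dimension at most $2$.

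For every $m\geq3$ there are two independent null words. One is the gradient of the path from $h_1$ to $h_2$ with $m$ spokes, which is nonzero and lies in the above kernel by \eqref{eq:gradient}. The other is the cherry $(t_1+t_2)^{m-1}[h_1,h_2]$, which does not lie in that kernel. This proves the claim for $m\geq4$. It also proves the claim for $m=3$, where the space of all words is $3$-dimensional.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proposition:trees}]
For $n=1$ and $s=1,2$, the group $\HH_{(0)}(I(1,s))=\HH_0(\Aut(F_1);H^{\otimes s})$ is $0$ and $\Q$, respectively.

Whenever every word annihilating $dZ_1(n,s)$ is null, the spaces $dZ_1(n,s)$ and $Z_0(n,s)$ have the same image in $J(n,s)$. Every level $0$ class is then represented by a cycle as in Lemma \ref{lemma:kernel}. Together with Lemma \ref{lemma:solve} and induction on $n$, this gives $\HH_{(0)}(I(n,1))=0$. It then shows that $B(n)$ is spanned by compositions for $n\geq3$. There are no compositions in rank $2$, so the same two lemmas give $\dim B(2)\leq1$.

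Finally, for $s=0$ and $n\geq2$ every word is null, since $[x,x]$ is a gradient and $[x,[x,x]]=0$. Lemma \ref{lemma:kernel} gives $\HH_{(0)}(I(n,0))=0$.
\end{proof}

\section{One inner cycle: the proof of Proposition \ref{proposition:necklaces}}\label{section:necklaces}

Fix $n\geq2$, and write $I$, $J$, and $E$ for the complexes of rank $n$ without legs. Write $I'=I(n-1,2)$, and let $J'$ be its quotient by the pairs having a cut edge that does not separate the two legs. Define
$$\tr=g_{12}(1-\pi_1)(1-\pi_2):J'\longrightarrow J.$$
This is a well-defined chain map. Indeed, the formula defines a chain map on $\oK(n-1,2)$. If a pair is decomposable, or has a cut edge with both legs on one side, then each of the four terms of its image is zero, is decomposable, or has a cut edge.

The map $\tr$ is unchanged by reversal. It raises the level by $1$ and the inner rank by at most $1$. On trivalent graphs with spanning trees the $\pi_i$ vanish, so there $\tr=g_{12}$.

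\begin{proof}[Proof of Proposition \ref{proposition:necklaces}]
By \eqref{eq:Z}, we have $\HH_{(1)}(I)=\HH_{(1)}(I^{\leq2})$ and $B(n-1)=\HH_{(0)}((I')^{\leq1})$. Both groups therefore map to $\HH_{(1)}(J^{\leq2})$, the second by $\tr$. It is enough to show that the first map is injective and that its image lies in the image of the second.

\setcounter{step}{0}
\begin{step}
The map $\HH_{(1)}(I^{\leq2})\to\HH_{(1)}(J^{\leq2})$ is injective.
\end{step}

Its kernel comes from $\HH_{(2)}((E/I)^{\leq2})$, so it suffices to show that $\HH_{(2)}(E_2/I)=0$. In \eqref{eq:level}, two leaves of the tree of pieces contribute at least $1$ each, by Proposition \ref{proposition:trees}. Either $b\geq1$ or there is a region, and by Lemma \ref{lemma:regions} every region of rank at most $2$ contributes at least $1$. So the level is at least $3$.

\begin{step}
Every level $1$ cycle of $J^{\leq1}$ equals $\tr(c)$ for a level $0$ cycle $c$ of $(J')^{\leq0}$.
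\end{step}

The level $1$ chains of $J^{\leq1}$ are the top-dimensional chains of $\gr_1J$, and they have dimension $n$. In $\gr_1J$, the inner cycle always has an edge outside the forest. So $\gr_1J$ is quasi-isomorphic to the complex in which $p\geq1$ such edges are marked, with the marks adding $p-1$ to the dimension. Filter this complex by $p$. The part with $p=1$ is $(J')^{\leq0}$ modulo reversal, and it maps to $\gr_1J$ by gluing. We must show that the parts with $p\geq2$ have no homology in dimension $n$.

For $p\geq2$, the marked edges cut the inner graph into $p$ trees. Each has two legs and some number $m_i\geq1$ of spokes, where $\sum m_i=n$. Since there are no cut edges, every inner edge off the path between the two legs lies in the forest.

For one such tree, first take homology with respect to collapsing inner edges. Each component of the inner forest then contributes a space of trivalent trees modulo the Jacobi relation. This space has a basis consisting of the trees in which all spokes meet the path between the legs. What remains is the complex of forests in a single graph, namely a path with $m_i$ spokes. This is the independence complex of a matroid, so its homology lies in the top dimension $m_i$. The part with $p$ marks thus has homology only in dimension $n+p-1$, as required.

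\begin{step}
Every level $0$ cycle of $(J')^{\leq0}$ is homologous in $(J')^{\leq1}$ to the image of a cycle of $(I')^{\leq1}$.
\end{step}

Define $E'$ and $E'_0$ as in \S\ref{section:cutting}, but allow marks only on cut edges that do not separate the legs. Then $(E')^{\leq0}\to(J')^{\leq0}$ is a quasi-isomorphism, so our cycle lifts to $(E')^{\leq0}\subset(E'_0)^{\leq1}$. It suffices to show that $\HH_{(0)}((E'_0/I')^{\leq1})=0$.

Regions of rank $0$ contribute nonnegatively to \eqref{eq:level}. Hence $\gr_r(E'_0/I')$ has no homology below level $r$, and the group in question equals $\HH_{(0)}(E'_0/I')$. Every marked edge has a side with no legs, and that side contains a leaf of the tree of pieces. By Proposition \ref{proposition:trees}, this leaf contributes at least $1$ to \eqref{eq:level}. So the group vanishes.

Every class in $\HH_{(1)}(I)$ is represented in $I^{\leq1}$. By Steps 2 and 3, its image in $\HH_{(1)}(J^{\leq2})$ lies in $\tr(B(n-1))$. Together with Step 1, this completes the proof.
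\end{proof}

\begin{thebibliography}{99}
\bibitem{Bartholdi} L. Bartholdi, The rational homology of the outer automorphism group of $F_7$, New York J. Math. 22 (2016).
\bibitem{BMS} H. Bass, J. Milnor, and J.-P. Serre, Solution of the congruence subgroup problem for $\mathrm{SL}_n$ $(n\geq3)$ and $\mathrm{Sp}_{2n}$ $(n\geq2)$, Publ. Math. IH\'ES 33 (1967).
\bibitem{BV} M. Bridson and K. Vogtmann, Automorphism groups of free groups, surface groups and free abelian groups, in \emph{Problems on mapping class groups and related topics}, Proc. Sympos. Pure Math. 74 (2006).
\bibitem{CHKV} J. Conant, A. Hatcher, M. Kassabov, and K. Vogtmann, Assembling homology classes in automorphism groups of free groups, Comment. Math. Helv. 91 (2016).
\bibitem{CV} J. Conant and K. Vogtmann, On a theorem of Kontsevich, Algebr. Geom. Topol. 3 (2003).
\bibitem{DV} A. Djament and C. Vespa, Sur l'homologie des groupes d'automorphismes des groupes libres \`a coefficients polynomiaux, Comment. Math. Helv. 90 (2015).
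\bibitem{Galatius} S. Galatius, Stable homology of automorphism groups of free groups, Ann. of Math. 173 (2011).
\bibitem{GKRW} S. Galatius, A. Kupers, and O. Randal-Williams, Cellular $E_k$-algebras, arXiv:1805.07184.
\bibitem{Gerlits} F. Gerlits, \emph{Invariants in chain complexes of graphs}, Ph.D. thesis, Cornell University, 2002.
\bibitem{Hatcher} A. Hatcher, Homological stability for automorphism groups of free groups, Comment. Math. Helv. 70 (1995).
\bibitem{HVCerf} A. Hatcher and K. Vogtmann, Cerf theory for graphs, J. London Math. Soc. 58 (1998).
\bibitem{HVRational} A. Hatcher and K. Vogtmann, Rational homology of $\Aut(F_n)$, Math. Res. Lett. 5 (1998).
\bibitem{Hepworth} R. Hepworth, On the edge of the stable range, Math. Ann. 377 (2020).
\bibitem{Johnson} D. Johnson, A survey of the Torelli group, Contemp. Math. 20 (1983).
\bibitem{Kontsevich} M. Kontsevich, Formal (non)commutative symplectic geometry, in \emph{The Gelfand Mathematical Seminars, 1990--1992}, Birkh\"auser, 1993.
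\bibitem{KMP} A. Kupers, J. Miller, and P. Patzt, Improved homological stability for certain general linear groups, Proc. London Math. Soc. 125 (2022).
\bibitem{Morita} S. Morita, Structure of the mapping class groups of surfaces: a survey and a prospect, Geom. Topol. Monogr. 2 (1999).
\bibitem{Putman} A. Putman, An infinite presentation of the Torelli group, Geom. Funct. Anal. 19 (2009).
\bibitem{RW} O. Randal-Williams, Cohomology of automorphism groups of free groups with twisted coefficients, Selecta Math. 24 (2018).
\end{thebibliography}

\end{document}
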